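\documentclass{article}
\usepackage{amssymb, amsmath}

\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\la}{\lambda}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\begin{document}
\title{Logarithmic asymptotics for the number of periodic orbits of the Teichm\"uller flow in large genus.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This note counts periodic orbits of the Teichm\"uller flow when the genus and the period are both allowed to grow.

Let $S$ be a closed oriented surface of genus $g\geq 2$. A pseudo-Anosov mapping class $\ph$ of $S$, with stretch factor $\la(\ph)$, defines a periodic orbit of length $\log\la(\ph)$ in the moduli space of quadratic differentials, and every periodic orbit arises in this way. Denote by $N(g,T)$ the number of conjugacy classes of pseudo-Anosov elements with $\log\la(\ph)\leq T$, and set $h=6g-6$. Throughout, $C$ stands for a positive {\it absolute} constant, which may change from line to line.

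\begin{theorem}\label{long}
For all $g\geq 2$ and $T\geq 2$,
$$
|\log N(g,T)-hT|\leq Cg\log (gT).
$$
\end{theorem}

For periods below $\log g$ the count obeys a different law.

\begin{theorem}\label{short}
For $2\leq T\leq \log g$,
$$
3gT-Cg\bigl(e^{-T/2}\log g+\log\log g\bigr)\leq \log N(g,T)-2g\log g\leq CgT.
$$
\end{theorem}

\begin{corollary}\label{regimes}
There is an absolute $T_0$ such that $\log N(g,T)$ is comparable to $g(T+\log g)$, with absolute constants, for all $g\geq2$ and $T\geq T_0$. If $g\to\infty$ and $T\to\infty$, then
$$
\log N(g,T)\sim
\begin{cases}
2g\log g, &\text{if } T/\log g\to 0;\\
(6g-6)T, &\text{if } T/\log g\to\infty.
\end{cases}
$$
\end{corollary}

{\bf Remark.} Fix $\eta>0$. By Theorem \ref{short}, if $g$ and $T$ are large and $T\leq(\frac23-\eta)\log g$, then $N(g,T)\geq g^{\eta g}e^{hT}$. The prime orbit theorem therefore cannot set in before the time $\frac23\log g$, and the term $g\log g$ in Theorem \ref{long} is necessary.

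\medskip

For a fixed genus the problem is well understood. Veech \cite{veech} gave exponential upper and lower bounds and conjectured that the exponent is $h$. Bufetov \cite{bufetov} found the logarithmic asymptotics in a fixed Rauzy class, with orbits ordered by the norm of the renormalization matrix. Eskin and Mirzakhani \cite{em} proved that the number of closed geodesics is asymptotic to $e^{hT}/hT$; for strata, see Eskin, Mirzakhani and Rafi \cite{emr} and Hamenst\"adt \cite{ham}. These results do not say how large $T$ must be in terms of $g$.

For a growing genus, Penner \cite{penner} showed that the shortest orbit has length of order $1/g$. Leininger and Margalit \cite{lm} bounded $N(g,L/g)$ above and below by polynomials in $g$, for fixed $L$. We know of no earlier determination of the order of $\log N(g,T)$ in $g$, even for a fixed $T$. Fletcher, Kahn and Markovic \cite{fkm} proved that the thick part of moduli space is covered by about $g^{2g}$ balls of fixed radius. On the logarithmic scale, Theorem \ref{short} says that orbits of large bounded length are almost as numerous as these balls.

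Here is the plan of the proof, which does not use mixing. For the upper bound in Theorem \ref{short}, we draw a graph with $O(g)$ edges on a surface lying on the orbit, and encode $\ph$ by the way the graph meets its image. The factor $g^{2g}$ is the number of graphs, as in \cite{km, fkm}. Short curves may be twisted too many times for this encoding, but conjugation collects the twists along each orbit segment of short curves into a single number. For the upper bound in Theorem \ref{long}, we count images of weighted pants decompositions, following an idea of \cite{abem, em}, with all constants polynomial in $g$.

The lower bound in Theorem \ref{short} comes from Thurston's construction \cite{thurston}. Given a square-tiled surface with long cylinders, a few extra handles suffice to make all its cylinders short. For the lower bound in Theorem \ref{long}, we turn multicurves into mapping classes of controlled norm. We then attach to each class two twists that make it pseudo-Anosov and can be recognized from its conjugacy class. They play the role of the fixed word attached in \cite{bufetov}.

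When $T$ is comparable to $\log g$, we determine $\log N(g,T)$ only up to a bounded factor. We expect that $\log N(g,T)\sim\max(2g\log g+3gT,\ 6gT)$ whenever $g,T\to\infty$, but we do not prove this.

\section{Curves, tubes and graphs.}

This section fixes the notation and collects the tools. See \cite{fm, ph} for background.

\subsection{Multicurves and markings.}

A {\it curve} is an isotopy class of essential simple closed curves. A {\it multicurve} is a sum $\sum a_cc$ of distinct disjoint curves with positive integer weights, and its {\it support} is $\sum c$. Write $i(\cdot,\cdot)$ for the intersection number and $\tau_c$ for the Dehn twist about $c$. For multicurves $x,y$ we have \cite[Proposition 3.4]{fm}
\begin{equation}\label{twist}
i(\tau_c^kx,y)+i(x,y)\geq |k|\,i(x,c)\,i(c,y).
\end{equation}
Extremal lengths on a Riemann surface satisfy $i(x,y)^2\leq\Ext(x)\Ext(y)$, and a $K$-quasiconformal map multiplies them by at most $K$.

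A {\it marking} consists of a pants decomposition $P$ and, for each $c\in P$, a curve $c^*$ which is disjoint from the other curves of $P$ and meets $c$ the least possible positive number of times. There are at most $g^{Cg}$ markings up to homeomorphism. A multicurve $\alpha$ is determined by its Dehn--Thurston coordinates $m_c=i(\alpha,c)$ and $t_c\in\mathbb Z$, $c\in P$. If $m_c>0$, then $\tau_c$ changes $t_c$ by $\pm m_c$. If $m_c=0$, then $t_c\geq0$ is the weight of $c$ in $\alpha$.

\subsection{A tiled model for a pseudo-Anosov class.}\label{model}

Let $\ph$ be pseudo-Anosov with $\log\la(\ph)\leq T$, where $T\geq2$. By a theorem of Bers \cite{bers}, $\ph$ is represented by a Teichm\"uller map $f$ of a hyperbolic surface $X$ to itself, of dilatation at most $e^{2T}$.

The annular cover of $X$ associated with a closed geodesic $c$ of length $\ell$ is conformally a flat cylinder of circumference $1$ and height $\pi/\ell$. Let $\delta(x)$ be the flat distance from a point $x$ to its boundary. The circle through $x$ has hyperbolic length between $1/\delta(x)$ and $\pi/(2\delta(x))$. Fix a large absolute $\delta_0$. If $\pi/\ell\geq2\delta_0+1$, call the subcylinder $\{\delta\geq\delta_0\}$ the {\it tube} $Z_c$. By the collar lemma, the tubes embed disjointly in $X$, and there are at most $3g-3$ of them.

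The complement $W$ of the tubes has area at most $4\pi g$ and bounded geometry up to the boundary. It therefore has a triangulation of bounded degree by at most $Cg$ triangles, uniformly bi-Lipschitz to equilateral ones, in which all boundary circles are divided into the same number of equal arcs. Cut each triangle into three quadrilaterals and make each of them a unit square. Rescale each tube to fit, and round its height to an integer $\mu_c\geq1$. We obtain a surface $Y$ tiled by unit squares and a piecewise smooth $C$-quasiconformal map $X\to Y$, by which we identify the two surfaces.

From now on lengths and areas are taken in $Y$. The {\it depth} of a point of a tube is its distance from the boundary of the tube. Points of $W$ have depth $0$.

\begin{proposition}\label{depth}
Let $K=Ce^{2T}$ with $C$ large enough. Then $f$ is $K$-quasiconformal on $Y$. If $x$ lies at depth $d\geq K$ in $Z_c$, then $\ph(c)$ has a tube, and $f(x)$ lies in it at depth at least $d/K$. The same holds for $f^{-1}$.
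\end{proposition}

Proof. Lift $f$ to a map between the annular covers of $c$ and $\ph(c)$. The point $x$ is separated from each boundary circle by an annulus of modulus $\delta(x)$. So $f(x)$ is separated from each boundary circle by an annulus of modulus at least $e^{-2T}\delta(x)$. Gr\"otzsch's theorem gives $\delta(f(x))\geq e^{-2T}\delta(x)-1$. Since depth is comparable to $\delta-\delta_0$, the Proposition follows.

\medskip

No curve is periodic under $\ph$. The curves having tubes thus split into {\it chains}, that is, maximal sequences $c,\ph(c),\dots,\ph^{r-1}(c)$ of such curves. Let $r(c)\leq 3g-3$ be the length of the chain containing $c$. By Proposition \ref{depth}, the last tube of a chain has height less than $2K$, and $\mu_c\leq K\mu_{\ph(c)}$ whenever $\mu_c\geq2K$. Hence
\begin{equation}\label{chain}
\mu_c\leq 2K^{r(c)}.
\end{equation}

\subsection{Graphs on the surface.}

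An embedded graph is {\it cellular} if its faces are discs, and {\it rooted} if an oriented edge is distinguished. The next two statements are proved in the Appendices.

\begin{proposition}\label{maps}
Up to homeomorphism, there are at most $C^ng^{2g}$ rooted cellular graphs with at most $n$ edges on a surface of genus $g\geq 1$, and at most $C^n$ on the sphere.
\end{proposition}

\begin{proposition}\label{marking}
Let $S$ be triangulated by $n$ triangles, and let $\alpha_0$ be a possibly empty family of disjoint, pairwise non-isotopic, essential cycles of edges. There is a marking with $\alpha_0\subset P$ whose remaining curves meet $\alpha_0$ minimally and cross the edges at most $n^C$ times. In each pair of pants, any two boundary circles are joined by an arc with at most $n^C$ crossings.
\end{proposition}

A {\it canonical system} is a family of $2g$ loops at a common point that cuts $S$ into the standard $4g$-gon. Any two canonical systems are related by an orientation-preserving homeomorphism.

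\begin{proposition}[\cite{lpvv}]\label{canonical}
For each cellular graph on $S$ with $n$ edges there is a canonical system crossing it at most $Cgn$ times.
\end{proposition}

\subsection{Annular projections.}

For curves $x,y$ meeting $c$, let $d_c(x,y)$ be the diameter of their projections to the arc complex of the annular cover of $c$ \cite{mm}. It satisfies the triangle inequality. There is an absolute $\kappa\geq10$ with the following properties.

\begin{enumerate}
\item[(P1)] If $i(x,y)=0$, then $d_c(x,y)\leq\kappa$. Also, $d_c(x,\tau_c^kx)\geq|k|-\kappa$.
\item[(P2)] If $c,c',x$ meet pairwise, then $\min(d_c(c',x),d_{c'}(c,x))\leq\kappa$.
\item[(P3)] $i(x,y)\geq(d_c(x,y)-\kappa)\,i(x,c)\,i(c,y)$.
\item[(P4)] Let $\ph$ be pseudo-Anosov, and let $d_c(\ph^{-m}x,\ph^mx)\geq10\kappa$ for all large $m$. Then $c$ is the core of a flat cylinder whose modulus reaches $2$ along the axis of $\ph$.
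\end{enumerate}

For (P1), see \cite{mm}. Property (P2) is Behrstock's inequality \cite{behrstock}, with the uniform constant due to Leininger; see \cite{mangahas}. For (P3), take a hyperbolic metric in which $c$ is short. All but a bounded number of the crossings between a lift of $x$ and a lift of $y$ then lie in the embedded collar. For (P4), note that $\ph^{\pm m}x$ approach the invariant foliations of $\ph$. By the Gauss--Bonnet formula, all but a bounded number of the crossings between two of their leaves in the annular cover lie in the flat cylinder \cite{rafi}. The number of crossings there is at most $2M+1$, where $M$ is the largest modulus along the axis.

\section{Counting conjugacy classes.}

The Theorems follow from four estimates, in which $g\geq2$ and $T\geq2$.

\begin{lemma}\label{upshort}
$N(g,T)\leq g^{2g}e^{CgT}$.
\end{lemma}

\begin{lemma}\label{uplong}
$N(g,T)\leq (gT)^{Cg}e^{hT}$.
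\end{lemma}

\begin{lemma}\label{lowshort}
There is an absolute $C_0$ such that, whenever $C_0\max(e^{-T/2},1/g)\leq\eps\leq1/C_0$,
$$
\log N(g,T)\geq 2g\log g+3gT-C\eps g(\log g+T)-Cg\log(1/\eps).
$$
\end{lemma}

\begin{lemma}\label{lowlong}
$N(g,T)\geq (gT)^{-Cg}e^{hT}$.
\end{lemma}

Theorem \ref{long} is the conjunction of Lemmas \ref{uplong} and \ref{lowlong}. The upper bound in Theorem \ref{short} is Lemma \ref{upshort}. For the lower bound, apply Lemma \ref{lowshort} with $\eps=C_0e^{-T/2}+1/\log g$. If this $\eps$ violates the hypothesis, then $T$ or $g$ is bounded. In that case, after increasing $C$, the claim reduces to $N(g,2)\geq1$, which holds by \cite{penner}. Corollary \ref{regimes} follows from the two Theorems and the monotonicity of $N(g,T)$ in $T$.

\section{Proof of Lemma \ref{upshort}.}

\subsection{The thick part.}

Take $\ph$, $f$, $Y$ and $K$ as in Subsection \ref{model}. For $0<s<1/2$, draw in each square of $W$ the four segments parallel to its sides at distance $s$ from them. In each square of a tube, draw only the two such segments that are parallel to the axis of the tube. The union $G_s$ is a cellular graph with at most $Cg$ edges and with all its vertices in $W$. Its isotopy class does not depend on $s$.

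For $U\subset Y$, let $x(U)$ be the number of points of $f(G_s\cap U)\cap G_{s'}$. The integral over $s'$ of the number of crossings of a path with $G_{s'}$ is at most twice the length of the path. Integrating next over $s$, and using $|Df|^2\leq K\det Df$, we get
$$
\iint x(U)\,ds\,ds'\leq4\int_U|Df|\leq2K\bigl(\area U+\area f(U)\bigr).
$$
The set $V$ of points of depth less than $K$ has area at most $CgK$. Proposition \ref{depth} for $f^{-1}$ gives $f(W)\subset V$ and $f(Z_c)\subset V\cup Z_{\ph(c)}$, where the last set is empty if $\ph(c)$ has no tube. The sets $f(Z_c)$ are disjoint. In view of (\ref{chain}), we can therefore choose $s,s'$ so that the two graphs are in general position and
$$
\frac{x(W)}{K^2}+\sum_c\frac{x(Z_c)}{K^{r(c)+1}}\leq Cg.
$$
Put $G=G_{s'}$, and change $f$ by an isotopy so that $f(G)$ is the former $f(G_s)$. Then remove, by further isotopies, all bigon faces of $G\cup f(G)$ whose closures contain no vertex of either graph. No edge gains crossings.

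Let $G^\circ$ be obtained from $G$ by deleting the edges that run through tubes, and choose one deleted edge $e_c$ for each tube. The faces of $G^\circ$ are discs, together with one annulus around each tube, bounded by at most $C$ edges. Put $G'=f(G^\circ)$, and let $y_c$ be the number of crossings of $f(e_c)$ with $G$. Then $G'$ crosses $G$ at most $CgK^2$ times, and
\begin{equation}\label{yc}
\sum_c y_cK^{-r(c)-1}\leq Cg.
\end{equation}

Each component of $G'$ contains an essential loop, and so meets $G$. Thus $G\cup G'$ is cellular. It has no bigon free of vertices, since such a bigon would contain one for $G\cup f(G)$. Call the collection $(G,G^\circ,\{e_c\},G')$, up to orientation-preserving homeomorphism, the {\it diagram}.

\begin{proposition}\label{diagrams}
There are at most $g^{2g}K^{Cg}$ diagrams.
\end{proposition}

Proof. By Proposition \ref{maps}, there are at most $C^gg^{2g}$ choices for $(G,G^\circ,\{e_c\})$. Let $v$ and $e$ be the total numbers of vertices and edges of $G$ and $G'$, not counting the crossings as vertices. Euler's formula for the faces $F$ of $G\cup G'$ reads
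$$
\sum_F(\deg F-4)=8g-8+4v-2e\leq Cg.
$$
At most $2e$ faces touch one of the $v$ vertices, and all other faces have even degree at least $4$. Call a face {\it plain} if it has degree $4$ and touches none of these vertices. It follows that the faces which are not plain have total degree at most $Cg$.

Cut $S$ along $G$ into polygons. In each polygon, call two arcs of $G'$ parallel if they are opposite sides of a plain face. Replace each maximal parallel family by a single arc, weighted by the size of the family. The outermost arcs of a family border faces that are not plain, so at most $Cg$ edges remain in all. Each polygon has become a connected planar graph. By Proposition \ref{maps}, there are at most $C^g$ choices for these graphs.

The weights are at most $Cg$ positive integers with sum at most $CgK^2$, which gives at most $K^{Cg}$ choices. These data determine $G'$ in each polygon, and the gluing along the edges of $G$ is forced. The Proposition is proved.

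\subsection{Twisting in the tubes.}

Fix a diagram. The map $f$ induces a bijection between the oriented edges of $G^\circ$ and those of $G'$. On a component of $G^\circ$, this bijection is determined by the image of one edge. If it is known on one side of an annular face, there are at most $C$ possibilities for it on the other side. So there are at most $C^g$ bijections. Fix one. It determines $\ph$ up to right multiplication by twists about the cores of the tubes. In particular, it determines the chains.

Consider the annular face of $G'$ corresponding to $Z_c$. Its core is essential and $G$ is cellular, so some path $\beta_c\subset G$ joins its two boundary components. Choose $\beta_c$ in terms of the diagram alone. Let $\ph_0$ be the class of a homeomorphism that induces our bijection and takes each $e_c$ to an arc disjoint from $\beta_c$. The arc $f(e_c)$ has the same endpoints and meets $\beta_c$ at most $y_c$ times. Therefore
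$$
\ph=\ph_0\prod_c\tau_c^{k_c},\qquad |k_c|\leq y_c+1.
$$
If $c$ and $c'=\ph(c)$ both have tubes, then $\tau_{c'}^{-1}\ph\,\tau_{c'}=\ph\,\tau_c^{-1}\tau_{c'}$. So the conjugacy class of $\ph$ depends only on $\ph_0$ and on the sums $k_\sigma=\sum_{c\in\sigma}k_c$ over the chains $\sigma$. Writing $r(\sigma)$ for the length of $\sigma$, we get from (\ref{yc}) that
$$
\sum_\sigma|k_\sigma|K^{-r(\sigma)-1}\leq Cg.
$$
The number of integer vectors satisfying this inequality is at most
$$
C^g\prod_\sigma K^{r(\sigma)+1}\leq C^gK^{6g}.
$$
Together with Proposition \ref{diagrams}, this gives $N(g,T)\leq g^{2g}K^{Cg}$. Lemma \ref{upshort} is proved.

\section{Proof of Lemma \ref{uplong}.}

\subsection{A marking with polynomial extremal lengths.}

Take $\ph$ and $Y$ as in Subsection \ref{model}. Collapse each tube to a circle, cut the squares into triangles, and apply Proposition \ref{marking} to these circles. Then restore the tubes. Round each $\mu_c$ down to a power of two, and put $\mu_c=1$ for the curves of $P$ without tubes. Set
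$$
w(c)=\mu_c^{-1/2},\qquad w(c^*)=\mu_c^{1/2}.
$$
Every curve $b$ of the marking satisfies $\Ext(b)\leq g^Cw(b)^2$. For the core of a tube this is clear. For any other curve, space its strands evenly along the edges. It is then the core of an embedded annulus of width at least $g^{-C}$. The length of this annulus is at most $g^C$, or at most $g^C\mu_c$ if $b=c^*$.

Define
$$
\|\alpha\|=\max_b\frac{i(\alpha,b)}{w(b)},
$$
where $b$ runs over the marking. Let $R=g^Ce^T$, and let $\Phi$ be the set of mapping classes $\gamma$ such that $\|\gamma b\|\leq Rw(b)$ for all $b$ in the marking.

A multitwist $t=\prod\tau_c^{j_c}$ with $0\leq j_c<\mu_c$ is represented by a $C$-quasiconformal shear of the tubes. So $t\ph t^{-1}$ is represented by a $Ce^{2T}$-quasiconformal map of $Y$. By the extremal length inequalities, it lies in $\Phi$ if the constant in $R$ is large. These $\prod\mu_c$ conjugates are distinct, since no nontrivial multitwist commutes with $\ph$.

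There are at most $g^{Cg}$ markings up to homeomorphism. By (\ref{chain}), there are at most $(CgT)^{3g}$ choices for the numbers $\mu_c$. It therefore suffices to prove that
\begin{equation}\label{phi}
\#\Phi\leq g^{Cg}R^h\prod_{c\in P}\mu_c.
\end{equation}

\subsection{Images of the pants decomposition.}

Let $\rho\geq1$. A multicurve $\alpha$ with $\|\alpha\|\leq\rho$ has $m_c\leq\rho\mu_c^{-1/2}$ and $i(\alpha,c^*)\leq\rho\mu_c^{1/2}$. Once all the numbers $m_c$ are given, $i(\alpha,c^*)$ depends only on $t_c$. If $m_c>0$, then by (\ref{twist}) two possible values of $t_c$ that are congruent modulo $m_c$ differ by at most $2\rho\mu_c^{1/2}$. If $m_c=0$, then $t_c\leq\rho\mu_c^{1/2}$. In either case $t_c$ takes at most $4\rho\mu_c^{1/2}$ values. Hence
\begin{equation}\label{multi}
\#\{\alpha:\|\alpha\|\leq\rho\}\leq\prod_c4\rho\mu_c^{1/2}\bigl(1+\rho\mu_c^{-1/2}\bigr)\leq8^{3g}\rho^h\prod_c\mu_c^{1/2}.
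\end{equation}

For $\gamma\in\Phi$, call the family $(\gamma c)_{c\in P}$ its {\it frame}. Put $a_c=\lfloor R/\|\gamma c\|\rfloor$; this is at least $1$. The classes with a given frame form at most $C^g$ cosets of the group generated by the $\tau_c$. If $\gamma$ and $\gamma\prod\tau_c^{k_c}$ both lie in $\Phi$, then (\ref{twist}) gives
$$
|k_c|\,\|\gamma c\|\leq\|\gamma\tau_c^{k_c}c^*\|+\|\gamma c^*\|\leq2R\mu_c^{1/2}.
$$
So at most $C^g\prod a_c\mu_c^{1/2}$ elements of $\Phi$ have the given frame.

On the other hand, the frame gives $\prod a_c$ multicurves $\sum j_c\,\gamma c$ with $1\leq j_c\leq a_c$. All of them have norm at most $3gR$, and each of them determines the frame up to $(3g-3)!$ choices. By (\ref{multi}), the sum of $\prod a_c$ over all frames is at most $g^{Cg}R^h\prod\mu_c^{1/2}$. This proves (\ref{phi}), and Lemma \ref{uplong} with it.

\section{Proof of Lemma \ref{lowshort}.}

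By a {\it pair} we mean two families $A,B$ of simple closed curves, the curves within each family being disjoint, such that $A\cup B$ is a cellular graph whose faces have degree at least $4$. Parallel curves are allowed. Pairs are counted up to orientation-preserving homeomorphism. Put $k=\lfloor(e^T-2)^{1/2}\rfloor$, and call a pair {\it short} if each of its curves passes through at most $k$ crossings.

\subsection{Thurston's construction.}

\begin{proposition}\label{pairs}
The number of short pairs on $S$ is at most $CT\,N(g,T)$.
\end{proposition}

Proof. We recall the construction of \cite{thurston}. Let $Q$ be the matrix counting the crossings of the curves of $A$ with those of $B$. Its row and column sums are at most $k$, so its operator norm $\theta$ is at most $k$. Take positive vectors $u,v$ with $Qv=\theta u$ and $Q^tu=\theta v$. Replace each crossing of the $i$-th curve of $A$ with the $j$-th curve of $B$ by a rectangle of height $u_i$ and width $v_j$.

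We obtain a flat structure $q$, normalized to have area one, all of whose cone angles are at least $2\pi$. Every curve of the pair is the core of a cylinder of modulus $1/\theta$. Suitable multitwists about $A$ and about $B$ are affine, and the derivatives of the first and of their product $\ph$ are
$$
U=\begin{pmatrix}1&\theta\\0&1\end{pmatrix},\qquad
D=\begin{pmatrix}1+\theta^2&\theta\\ \theta&1\end{pmatrix}.
$$
Thus $\ph$ is pseudo-Anosov, and $\la+\la^{-1}=\theta^2+2\leq e^T$ for $\la=\la(\ph)$. The pair is recovered from $q$ and $\theta$ by cutting the horizontal and the vertical cylinders into pieces of modulus $1/\theta$.

Fix $\ph$, and with it $\theta$ and $D$. Any other pair giving a conjugate of $\ph$ can be moved so that it gives $\ph$ itself. Its flat structure has the same invariant foliations, so it equals $D^sq$ for some $s\in\mathbb R$. Moving the pair by a power of $\ph$, we may assume $0\leq s<1$.

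Suppose two values $s\neq s'$ occur, and put $z=(s-s')\log\la$. The Veech group of $D^sq$ is discrete, and it contains both $U$ and $D^{s-s'}UD^{s'-s}$. The lower left entry of $D^{s-s'}$ is $2\sinh z/\sqrt{4+\theta^2}$. So the lower left entry of $D^{s-s'}UD^{s'-s}$ has absolute value $4\theta\sinh^2z/(4+\theta^2)$. By Shimizu's lemma \cite{shimizu}, this nonzero number is at least $1/\theta$. Hence $\sinh|z|\geq1/2$, and at most $CT$ values of $s$ occur. The Proposition is proved.

\subsection{Cutting long cylinders.}

Choose an integer $j$ so that $d=g-2j$ lies in $[\eps g,\eps g+2]$, and put $n=2\lfloor dk/16\rfloor$. By taking $C_0$ large we make $k$, $d$ and $n/g$ as large as we wish.

The number of rooted trivalent graphs with one face on a surface of genus $j$ is \cite{wl}
$$
\frac{2(6j-3)!}{12^j\,j!\,(3j-2)!}\geq(j/C)^{2j}.
$$
Take two such ribbon graphs. Give the $6j-3$ edges of each one integer lengths, all at least $2$, with sum $n/2$. Join the two graphs by a horizontal cylinder made of $n$ unit squares. This is a square-tiled surface of genus $2j$, with cone angles $2\pi$ and $3\pi$.

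The horizontal midline $A$ and the vertical midlines $B$ form a pair with $n$ crossings. Its faces have degree $4$ or $6$. Each of its edges separates two distinct faces, since each side of a square has distinct endpoints. The pair determines the two metric graphs, so the number of pairs obtained is at least
\begin{equation}\label{base}
C^{-g}g^{4j}(n/g)^{12j-8}.
\end{equation}

We now make each of these pairs short. For every curve of $B$ with more than $k$ crossings, divide its edges into consecutive blocks of size between $k/4$ and $k/2$. Let $d_B$ be the number of these blocks minus the number of these curves. Then $d_B\leq4n/k\leq d/2$. Divide the edges of $A$ into $d-d_B+1$ consecutive blocks of nearly equal size. These sizes lie between $k/10$ and $k/2$.

Say that two edges conflict if they border a common face. An edge conflicts with at most $10$ others. Haxell's theorem \cite{haxell} states that, in a graph of maximal degree $\Delta$, disjoint sets of at least $2\Delta$ vertices each have pairwise non-adjacent representatives. So we can choose one edge in every block, with no conflicts.

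Remove the chosen edges from the ribbon graph $A\cup B$. It stays connected, because each removal merges two distinct faces. A curve with $r$ chosen edges falls into $r$ arcs, each with at most $k$ crossings. Close up each arc by a new edge joining its two free ends.

In the new ribbon graph, the $r$ faces to the left of the chosen edges of a curve have merged into one face, and so have the $r$ faces to the right. The other faces are unchanged. So all faces still have degree at least $4$, and the number of faces has dropped by $2\sum(r-1)=2d$. The new graph is therefore a short pair on a surface of genus $2j+d=g$.

The old pair is recovered from the new one by rejoining at most $4d$ half-edges. Our construction is thus at most $n^{Cd}$-to-one. We have $\log(n/g)\geq T/2-\log(1/\eps)-C$ and $\log n\leq\log g+T$. Dividing (\ref{base}) by $n^{Cd}$ and applying Proposition \ref{pairs}, we obtain Lemma \ref{lowshort}.

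\section{Proof of Lemma \ref{lowlong}.}

\subsection{Mapping classes of bounded norm.}

Fix two curves $a,b$ that fill $S$ and satisfy $i(a,b)\leq Cg$; see \cite{ah}. By Proposition \ref{canonical}, there is a canonical system $\Sigma$ crossing them at most $g^C$ times. For a curve $x$, let $|x|$ be the least number of crossings with $\Sigma$ of a closed path freely homotopic to $x$. Extend $|\cdot|$ linearly to multicurves. The minimum is attained by disjoint embedded representatives of the components \cite{fhs}.

In the polygon $S\setminus\Sigma$, a curve $x$ consists of $|x|$ chords. Hence $i(x,y)\leq|x||y|$. In this section we put
$$
\|\gamma\|=\sup_x\frac{|\gamma x|}{|x|}.
$$
This norm is submultiplicative, and $\la(\gamma)\leq\|\gamma\|$ if $\gamma$ is pseudo-Anosov. A twist about $c$ inserts a copy of $c$ at each crossing with $c$, so $\|\tau_c^k\|\leq1+|k||c|^2$.

For $\rho\geq g^C$, the number of multicurves with $|\alpha|\leq\rho$ lies between $g^{-Cg}\rho^h$ and $(\rho+1)^{6g}$. For the upper bound, triangulate the polygon by diagonals and use normal coordinates. For the lower bound, take a marking from Proposition \ref{marking} for a triangulation refining $\Sigma$, with $\alpha_0$ empty. Then all multicurves with even $m_c$ and with $0\leq m_c,t_c\leq\rho g^{-C}$ satisfy $|\alpha|\leq\rho$.

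\begin{proposition}\label{lattice}
For $\rho\geq1$, there are at least $g^{-Cg}\rho^h$ mapping classes with $\|\gamma\|\leq\rho$.
\end{proposition}

Proof. Let $\alpha_0$ be a multicurve with all weights $1$, in minimal position with respect to $\Sigma$. Its chords cut the polygon into pieces. Call a piece {\it plain} if it is a quadrilateral between two chords and contains no corner of the polygon. No chord returns to the side it starts from, so the other pieces have at most $Cg$ sides in all.

The plain pieces are glued end to end into strips. No strip closes up, since $\alpha_0$ has no parallel components. Let $H$ be the union of $\alpha_0$ and the segments of $\Sigma$ that border pieces which are not plain. This is a cellular graph with at most $Cg$ edges. Any two points of a face of $H$ are joined within that face by a path with at most $|\alpha_0|$ crossings with $\Sigma$.

By Proposition \ref{canonical}, there is a mapping class $\gamma_0$ such that $\gamma_0\Sigma$ crosses $H$ at most $g^C$ times. Fix one for each $\alpha_0$. Then
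\begin{equation}\label{back}
|\gamma_0^{-1}\alpha_0|\leq g^C.
\end{equation}
The graph $H$ cuts the polygon $S\setminus\gamma_0\Sigma$ into at most $g^C$ regions. So for each curve $x$, the curve $\gamma_0x$ is homotopic to a path crossing $H$ at most $g^C|x|$ times. Adjusting this path inside the faces of $H$, we make it cross $\Sigma$ at most $g^C|x||\alpha_0|$ times.

Now let $\alpha=\sum a_cc$ have support $\alpha_0$, and put
$$
\gamma_\alpha=\Bigl(\prod_c\tau_c^{a_c}\Bigr)\gamma_0.
$$
At each crossing of our path with a curve $c\subset\alpha_0$, the twists add at most $a_c|c|\leq|\alpha|$ crossings with $\Sigma$. Hence $\|\gamma_\alpha\|\leq g^C|\alpha|$.

Since $\gamma_\alpha^{-1}\alpha_0=\gamma_0^{-1}\alpha_0$, inequality (\ref{back}) shows that $\gamma_\alpha$ determines $\alpha_0$ up to $g^{Cg}$ choices. Given $\alpha_0$, the product $\gamma_\alpha\gamma_0^{-1}$ determines the weights. So the map $\alpha\mapsto\gamma_\alpha$ is at most $g^{Cg}$-to-one. This proves the Proposition for $\rho\geq g^C$. For smaller $\rho$ the identity alone suffices, after increasing $C$.

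\subsection{Attaching two twists.}

If $\gamma a$ does not meet $b$, then it meets $a$, because $a$ and $b$ fill. In that case $\tau_a\gamma a$ meets $b$, by (\ref{twist}). At the cost of a factor $g^C$ in the norm and a factor $2$ in the count, we may thus keep only those $\gamma$ with $i(\gamma a,b)\neq0$.

Let $L=20\lceil\kappa\rceil$. By (P1), we can choose $k,l\in\{0,3L\}$ so that
$$
d_a(\gamma^{-1}b,\tau_a^kb)\geq L,\qquad d_b(a,\tau_b^l\gamma a)\geq L.
$$
Put $\ph=\tau_a^k\tau_b^l\gamma$, so that $\|\ph\|\leq g^C\|\gamma\|$. Define curves $c_n$, $n\in\mathbb Z$, by
$$
c_0=a,\qquad c_1=\tau_a^kb,\qquad c_{n+2}=\ph c_n.
$$
Then $c_{-1}=\gamma^{-1}b$ and $c_2=\tau_a^k\tau_b^l\gamma a$. Consecutive curves meet, $c_0$ and $c_1$ fill, and $d_{c_n}(c_{n-1},c_{n+1})\geq L$ for all $n$.

We claim that, for $m<n$, the curve $c_m$ meets $c_n$ and $d_{c_n}(c_m,c_{n-1})\leq\kappa$. This is clear for $n=m+1$. If it holds for $n-1$, then $d_{c_{n-1}}(c_m,c_n)\geq L-\kappa$. So $c_m$ meets $c_n$ by (P1), and the bound follows from (P2). The same argument applies with the order reversed. Therefore
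\begin{equation}\label{large}
d_{c_n}(c_m,c_{m'})\geq L-2\kappa\qquad\text{for } m<n<m'.
\end{equation}
By (P3), the number $i(c_0,c_n)$ increases strictly with $|n|$, on each side of $0$.

\begin{proposition}\label{pa}
The class $\ph$ is pseudo-Anosov.
\end{proposition}

Proof. Otherwise $\ph^jx=x$ for some curve $x$ and some $j\geq1$. The curve $x$ meets $c_n$ for $n=0$ or $n=1$. One of the numbers $d_{c_n}(x,c_{n\pm1})$ is at least $L/2$. Suppose that $d_{c_n}(x,c_{n-1})\geq L/2$; the other case is symmetric. By periodicity, the same holds for $p=n+2jm$, $m\geq1$, in place of $n$. By the claim above, $d_{c_p}(x,c_0)\geq L/2-\kappa$. Now (P3) gives $i(x,c_0)\geq i(c_0,c_p)$, and the right-hand side tends to infinity with $m$. This contradiction proves the Proposition.

\medskip

It remains to bound the number of these classes $\ph$ in one conjugacy class. Let $\psi$ represent that conjugacy class, with $\log\la(\psi)\leq T$. Call a curve {\it big} if it is the core of a cylinder whose modulus reaches $2$ along the axis of $\psi$.

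A cylinder of largest modulus $M$, attained at time $t_0$, has modulus $M/\cosh(2(t-t_0))$ at time $t$. So a big curve has extremal length less than $1$ during a time interval of length at least $1$. Two curves with extremal length less than $1$ are disjoint, so at most $3g-3$ of these intervals contain a given time. Since $\psi$ translates the axis by at most $T$, the big curves form at most $3gT$ orbits under $\psi$.

Suppose that $\ph=u\psi u^{-1}$. By (\ref{large}) and (P4), the curves $u^{-1}c_0$ and $u^{-1}c_1$ are big. Multiplying $u$ by a power of $\psi$, we may assume that $u^{-1}c_0$ is one of at most $3gT$ fixed representatives. There are at most $3gT$ choices for the orbit of $u^{-1}c_1$. By the monotonicity of $i(c_0,c_n)$, at most two curves of that orbit meet $u^{-1}c_0$ exactly $i(a,b)$ times.

The pair $(c_0,c_1)$ has two possible values. As it fills, its stabilizer has order at most $4i(a,b)$. Hence there are at most $Cg^3T^2$ possibilities for $u$, and so for $\ph$. Each $\ph$ comes from at most four classes $\gamma$.

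Apply Proposition \ref{lattice} with $\rho=g^{-C}e^T$, where $C$ is so large that $\|\ph\|\leq e^T$ for all the classes just constructed. If $\rho\geq1$, we obtain
$$
N(g,T)\geq g^{-Cg}T^{-2}e^{hT}.
$$
If $\rho<1$, the same bound follows from $N(g,T)\geq1$ after increasing $C$. Lemma \ref{lowlong} is proved, and with it Theorems \ref{long} and \ref{short}.

\section{Appendix A: The number of cellular graphs.}

We prove Proposition \ref{maps} by the standard decomposition into a tree and a dual tree. Choose a spanning tree of the graph. Among the remaining edges, choose a set dual to a spanning tree of the dual graph. By Euler's formula, $2g$ edges are left over.

The first tree, together with the $4g$ ends of the leftover edges, is described by a word of length at most $2n$ in three letters, read while walking around the tree. The ends can be paired in $(4g-1)!!\leq(4g)^{2g}$ ways. This reconstructs a graph with a single face. The edges of the second set are disjoint chords of that face, so they can be inserted in at most $C^n$ ways. The root has at most $2n$ positions. Since $2g\leq n$, the total is at most $C^ng^{2g}$. On the sphere there are no leftover edges.

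\section{Appendix B: Markings of polynomial length.}

We prove Proposition \ref{marking} by taking level curves of a Morse function, as in \cite{ht}. Subdivide the triangulation barycentrically twice. Let $u$ be affine on the triangles, equal to zero on $\alpha_0$, and with distinct positive values at the other vertices. A level set containing no vertex crosses each edge at most once. Modify $u$ in small discs around the vertices, so as to split multiple saddles into simple saddles at distinct levels. Every regular level set then crosses the edges at most $n^C$ times.

Take one regular level between each two consecutive critical levels. These levels cut $S\setminus\alpha_0$ into discs, annuli and pairs of pants. After discarding inessential and parallel curves, we are left with a pants decomposition $P\supset\alpha_0$.

Each pair of pants of $P$ is divided by the triangulation into at most $n^C$ cells. So any two of its boundary circles are joined by a simple arc with at most $n^C$ crossings. Finally, each $c^*$ is assembled from a bounded number of copies of such arcs and of arcs running along the boundaries of the pants adjacent to $c$. The Proposition is proved.

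\end{document}
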